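# On the Removal of Gaussian Noise from Chaotic Trajectories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lalley showed that the trajectory of a uniformly hyperbolic system cannot be recovered from observations with Gaussian noise, however small the noise is. We prove that this is not a general feature of chaos: there are real-analytic, volume preserving, exponentially mixing systems whose trajectories can be recovered exactly at a positive noise level. For the frame flow of a closed hyperbolic manifold, this happens if and only if the manifold has dimension at least four. In that case, for small noise, a least squares estimator based on $n$ observations has mean square error $O(n^{-1}\log n)$ along the trajectory. We also characterise all observable measure preserving systems that can be denoised at some noise level, by an inequality between entropy and distance which determines the critical noise level within a factor of two.

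## 1 Introduction

Recovering the path of a deterministic system from noisy measurements is a basic problem in time series analysis and data assimilation; see [12] for a survey. Let $F$ be a homeomorphism of a compact metric space $(M,d)$ preserving a probability measure $\mu$, and let $H:M\to\mathbb R^{d_o}$ be Lipschitz. The initial position $X$ has law $\mu$, and we observe
$$Y_i=H(F^iX)+\sigma Z_i,\qquad i\in\mathbb Z,\tag{1.1}$$
where the $Z_i$ are i.i.d. standard Gaussian vectors independent of $X$. The *denoising problem* of Lalley and Nobel [9, 10] asks whether $X,\dots,F^{n-1}X$ can be estimated from $Y_0,\dots,Y_{n-1}$ with an average error tending to zero.

For chaotic systems, the positive results of [9, 10] require bounded noise, and their results for Gaussian noise are negative. This led to the view, summarised in [11], that the size of the support of the noise decides the matter. Two questions were left open. Can Gaussian noise be removed from *any* smooth chaotic system with its natural invariant measure? Which property of the dynamics decides this?

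We answer both. The first answer is yes, and the examples include classical systems. In the class that we study, the outcome depends on the number of neutral directions: three suffice, and two do not. The second question is answered for general systems by Theorem 5.1.

Our starting point is the idea of Paulin, Jasra, Crisan and Beskos [14] that a displacement along a *leaf* (stable) or *anti-leaf* (unstable) set changes a trajectory by a summable amount. Such a displacement has a bounded statistical cost, whatever the number of observations. By contrast, a neutral displacement of size $\delta$ costs $g\delta^2$ over $g$ steps. Suppose that two trajectories separate and then meet again. They can be confused for $g$ further steps only if their neutral offset is $O(g^{-1/2})$. We randomise this offset by sliding the trajectories along anti-leaves, at bounded cost. If the offset spreads in $r$ directions, then it is small enough with probability of order $g^{-r/2}$, which is summable in $g$ exactly when $r\ge3$.

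Section 2 states the result for the frame flow and introduces a class of systems containing it. Sections 3 and 4 prove upper and lower bounds on the error in this class. Section 5 gives the general characterisation, and Section 6 the applications. The technical lemmas for the lower bounds are proved in the Appendix.

### 1.1 Preliminaries

We write $Y^{(n)}=(Y_0,\dots,Y_{n-1})$ and
$$D_n(x,x'):=\sum_{i=0}^{n-1}d(F^ix,F^ix')^2,\qquad B_n(x,r):=\{x':D_n(x,x')\le r\}.$$
Note that $D_n^{1/2}$ is a metric. Positive constants $C,c$ may change from line to line, and depend only on the system and on $H$. The optimal error is
$$R_n(\sigma):=\inf\frac1n\sum_{i=0}^{n-1}\mathbb E\,d(\hat X_i,F^iX)^2,$$
where the infimum is over measurable functions $\hat X_i$ of $Y^{(n)}$.

We call the system *recoverable at level $\sigma$* if $X$ is almost surely a function of $(Y_i)_{i\in\mathbb Z}$. Let $R_\infty(\sigma)$ be the optimal mean square error for $X$ given this whole sequence. By stationarity $R_n\ge R_\infty$. Since any estimator can be approximated by one using finitely many observations, we also have $R_n\to R_\infty$. Thus $R_n\to0$ in the recoverable case, and $\inf_nR_n>0$ otherwise. One can always add noise, so there is a *critical level* $\sigma_c\in[0,\infty]$ below which the system is recoverable and above which it is not.

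The following condition is a uniform version of Assumption 4.1 of [14].

**Assumption 1.1.** There are $j_0\ge0$ and $c>0$ such that for all $x,x'\in M$,
$$\max_{0\le i\le j_0}|H(F^ix)-H(F^ix')|\ge c\,d(x,x').$$

It holds when the whole state is observed, as in [9, 10]. On a manifold it also holds for any partial observation whose delay map is a smooth embedding; see [17].

For a finite Borel partition $P$, let $P_n(x)$ list the cells containing $x,\dots,F^{n-1}x$. We write $\operatorname{Ent}$ for Shannon entropy, $I$ for mutual information, and $h_\mu(F)$ for Kolmogorov–Sinai entropy.

**Lemma 1.1 (Information bounds).**

(a) For every $r>0$,
$$I(X;Y^{(n)})\le-\mathbb E\log\mu(B_n(X,r))+\frac{\operatorname{Lip}(H)^2r}{2\sigma^2}.$$

(b) If the system is recoverable at level $\sigma$, then $\operatorname{Ent}(P_n(X)\mid Y^{(n)})=o(n)$ for every $P$. Consequently $\liminf_n n^{-1}I(X;Y^{(n)})\ge h_\mu(F)$.

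*Proof.* Let $p_x$ be the density of $Y^{(n)}$ given $X=x$, and $p=\int p_x\,d\mu(x)$. By Jensen's inequality, $\log p$ is at least $\log\mu(B_n(x,r))$ plus the average of $\log p_{x'}$ over $x'\in B_n(x,r)$. For such $x'$, the relative entropy of $p_x$ with respect to $p_{x'}$ is at most $\operatorname{Lip}(H)^2r/2\sigma^2$. This gives (a).

For (b), stationarity bounds the conditional entropy by
$$n\operatorname{Ent}(P_1(X)\mid Y_{-l},\dots,Y_l)+2l\log|P|.$$
The coefficient of $n$ tends to zero as $l\to\infty$, by martingale convergence. $\square$

### 1.2 Comparison with earlier work

Lalley [9] proved that Gaussian noise cannot be removed for Axiom A diffeomorphisms. Lalley and Nobel [10, Theorem 4] extended this to ergodic systems with a *homoclinic coupling*. This is a coupling of $\mu$ with itself under which, with positive probability, the two trajectories are distinct and their distances are summable over $\mathbb Z$. Our lower bound covers systems without such a coupling (Remark 6.1). The lower bounds of [14] concern the two ends of the observation window, and do not decide the denoising problem.

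On the positive side, systems of zero entropy are recoverable at every level by Furstenberg's filtering theorem [4]; see also McGoff and Nobel [13], who use joinings to study least squares in this case. Gray, Ornstein and Dobrushin [6] and Kieffer [8] constructed processes of positive entropy that pass through a discrete noisy channel without error. Those processes are built by coding, for a given channel. To our knowledge, no smooth system of positive entropy was known to be recoverable with respect to volume, or any other physical measure.

Several tools are borrowed. Lemma 1.1(a) is a standard bound (see [7]), and our analysis of least squares follows the method of [1]. The variational inequality in Section 5 is used as in [15]. Lemma A.1 is a decorrelation estimate of a familiar kind (see [2]). The summability of $g^{-r/2}$ plays the same role here as in Pólya's recurrence theorem and in pinning models [3].

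## 2 The frame flow, and its leaf structure

### 2.1 Introduction to the model

Consider a closed connected oriented hyperbolic manifold of dimension $m\ge2$, and let $M$ be its bundle of oriented orthonormal frames. The frame flow moves a frame by parallel transport along the geodesic determined by its first vector. Fix $\tau>0$, let $F$ be the time-$\tau$ map, and let $\mu$ be the normalised volume. This system is real-analytic and exponentially mixing, and has entropy $(m-1)\tau$.

**Theorem 2.1 (Denoising the frame flow).** Suppose that Assumption 1.1 holds.

(a) If $m\ge4$, then $0<\sigma_c<\infty$. There are $\sigma_0,C>0$ such that
$$R_n(\sigma)\le C\sigma^2\,\frac{\log(n/\sigma)}{n}\qquad\text{for }0<\sigma\le\sigma_0,\ n>j_0.$$

(b) If $m\in\{2,3\}$, then $\inf_nR_n(\sigma)>0$ for every $\sigma>0$.

We deduce this in Section 6.1 from results for the following class.

### 2.2 A class of homogeneous systems

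**Assumption 2.1.** We have $M=\Gamma\backslash G$, where $G$ is a connected Lie group and $\Gamma$ is a cocompact lattice, and $\mu$ is the probability measure invariant under right translations. There is an automorphism $\alpha$ of $G$ with $F(xw)=F(x)\alpha(w)$ for $x\in M$, $w\in G$. The Lie algebra has a $D\alpha$-invariant splitting $\mathfrak g^s\oplus\mathfrak g^0\oplus\mathfrak g^u$ and an inner product such that, for some $\theta\in(0,1)$,
$$\|D\alpha|_{\mathfrak g^s}\|\le\theta,\qquad D\alpha|_{\mathfrak g^0}=\mathrm{id},\qquad\|D\alpha^{-1}|_{\mathfrak g^u}\|\le\theta.$$

We use the corresponding left-invariant metric on $G$ and its quotient $d$ on $M$. Put
$$k:=\dim\mathfrak g^0,\qquad h:=\log|\det D\alpha|_{\mathfrak g^u}|.$$
Pesin's entropy formula gives $h_\mu(F)=h$.

The three subspaces are subalgebras, and we denote their connected subgroups by $G^s,G^0,G^u$. The sets $xG^s$ and $xG^u$ play the roles of the leaf and anti-leaf sets of $x$. We write $|w|$ for the distance from $w$ to the identity $1$ in $G$, and $\|\cdot\|$ for the intrinsic distance to $1$ in each subgroup. These are symmetric and subadditive, and $|\cdot|\le\|\cdot\|$.

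Since $G^0$ normalises $G^s$ and $G^u$, multiplication $G^s\times G^0\times G^u\to G$ is a local diffeomorphism at every point. Hence there are $r_0,C_0>0$ such that every $w$ with $|w|\le r_0$ has a unique factorisation into small factors,
$$w=s(w)z(w)u(w),\qquad\|s(w)\|+\|z(w)\|+\|u(w)\|\le C_0|w|,$$
and satisfies $d(x,xw)=|w|$ for all $x$. We call $z(w)$ the *neutral offset* between $x$ and $xw$.

Let $\pi_0$ be the projection onto $\mathfrak g^0$ along the splitting. For $s\in G^s$, define
$$L_s:\mathfrak g^u\to\mathfrak g^0,\qquad L_sV:=\pi_0\operatorname{Ad}(s^{-1})V.$$
We have $\exp(-\lambda V)s=s\exp(-\lambda\operatorname{Ad}(s^{-1})V)$. So in the local factorisation near any product $su$,
$$\frac{d}{d\lambda}\Big|_{\lambda=0}z\big(\exp(-\lambda V)su\big)=-L_sV.\tag{2.1}$$
Thus $L_s$ describes how the neutral offset changes when we slide along an anti-leaf.

**Lemma 2.1 (Distances along leaves and anti-leaves).**

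(a) For $s\in G^s$, $z\in G^0$, $u\in G^u$ and $0\le i\le n$,
$$d\big(F^ix,F^i(xsz\alpha^{-n}(u))\big)\le\theta^i\|s\|+\|z\|+\theta^{n-i}\|u\|.$$

(b) There is $\varepsilon_0\in(0,r_0)$ such that if $|w|\le\varepsilon_0$ and $d_i:=d(F^ix,F^i(xw))\le\varepsilon_0$ for $0\le i<n$, then $\|z(w)\|+\|\alpha^i(u(w))\|\le C_0d_i$ for these $i$.

(c) For $0<\rho\le1$, we have $\mu(B_n(x,\rho^2))\ge c\rho^{\dim M}n^{-k/2}e^{-hn}$.

*Proof.* Part (a) follows from $F^i(xw)=F^i(x)\alpha^i(w)$.

For (b), choose $\varepsilon_0$ so that $|w|\le\varepsilon_0$ implies that $|\alpha(w)|\le r_0$ and that $\alpha$ maps the factors of $w$ to those of $\alpha(w)$. By induction, $|\alpha^i(w)|=d_i$, and the factors of $\alpha^i(w)$ are $\alpha^i(s(w))$, $z(w)$ and $\alpha^i(u(w))$.

For (c), part (a) shows that $B_n(x,\rho^2)$ contains the points $xsz\alpha^{-n}(u)$ with $\|s\|,\|u\|\le c\rho$ and $\|z\|\le c\rho/\sqrt n$. Near $1$, Haar measure is comparable to the product of the Haar measures of the three subgroups. Finally, $\alpha^{-n}$ multiplies volume in $G^u$ by $e^{-hn}$. $\square$

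## 3 Upper bounds for a class of chaotic systems

### 3.1 Results

**Assumption 3.1.** The map $L_s$ has rank at least three for every $s\in G^s\setminus\{1\}$.

Let $\mathcal N\subset M$ be a maximal set whose distinct points satisfy $D_n(x,x')>\sigma^2$. It is finite by compactness. Let $\hat X$ minimise $\sum_{i=0}^{n-1}|Y_i-H(F^ix)|^2$ over $x\in\mathcal N$.

**Theorem 3.1 (Upper bound for least squares).** Under Assumptions 1.1, 2.1 and 3.1, there are $\sigma_0\in(0,1/2]$ and $C$ such that
$$\mathbb E\,D_n(X,\hat X)\le C\sigma^2\log(n/\sigma)\qquad\text{for }0<\sigma\le\sigma_0,\ n>j_0.$$
The same holds for any independent centred noise vectors, independent of $X$, satisfying $\mathbb Ee^{\langle\lambda,Z_i\rangle}\le e^{|\lambda|^2/2}$ for all $\lambda$.

The proof rests on the following estimate.

**Proposition 3.1 (Two independent trajectories).** Under Assumptions 2.1 and 3.1, there are $\beta,C$ such that for every $n$,
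$$\iint e^{-\beta D_n(x,x')}\,d\mu(x)\,d\mu(x')\le Ce^{-hn}.$$

By Lemma 2.1(c), pairs that stay close throughout already contribute $e^{-hn}$, up to a polynomial factor. The proposition says that pairs which separate and meet again add nothing to this exponential rate.

### 3.2 Proofs

*Proof of Proposition 3.1.* Write $d_i=d(F^ix,F^ix')$. Fix a small $\varepsilon\le\varepsilon_0/4$, and put $a:=\varepsilon/\max(1,\operatorname{Lip}F^{-1})$. No constant below depends on $\beta\ge1$.

*Step 1: splitting into runs.* Call a time $i\in[0,n)$ *far* if $d_i>\varepsilon$. Let $b$ be the number of far times. The remaining times form maximal intervals $[t_j,t_j+g_j)$, $1\le j\le J$, which we call *runs*. If $t_j>0$, then $t_j-1$ is far, so $d_{t_j}\ge a$. Define
$$f_g(x,x'):=\mathbf 1\{d_0\ge a\}\,\mathbf 1\{d_i\le\varepsilon\text{ for }0\le i<g\}\,e^{-D_g(x,x')}.$$
The pairs with a given set of far times contribute at most
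$$e^{-\beta\varepsilon^2b}\iint\prod_{j=1}^Jf_{g_j}(F^{t_j}x,F^{t_j}x')\,d\mu(x)\,d\mu(x').\tag{3.1}$$
For a run starting at time $0$, the lower bound on $d_0$ is omitted, here and below.

*Step 2: sliding along anti-leaves.* Let $\mathcal B$ be the closed ball in $G^u$ of radius $\eta:=a(1-\theta)/8$. Let $v_j,v_j'$ be independent and uniform on $\mathcal B$. By invariance of $\mu$, the integral in (3.1) is unchanged if we replace $x$ by
$$x\,\alpha^{-t_1}(v_1)\cdots\alpha^{-t_J}(v_J),$$
and likewise $x'$, using the $v_j'$.

At time $t_j$ the first point becomes $y_jv_jr_j$. Here $y_j$ depends only on $x,v_1,\dots,v_{j-1}$, and $r_j=\prod_{l>j}\alpha^{t_j-t_l}(v_l)$. Since $t_{j+1}\ge t_j+g_j$,
$$\|\alpha^i(r_j)\|\le\frac{\eta\,\theta^{g_j-i}}{1-\theta}\qquad(0\le i<g_j).$$
The same applies to the second point. Deleting $r_j$ and $r_j'$ therefore changes the $i$th distance in the run by at most $(a/4)\theta^{g_j-i}$. These changes are summable, so the $j$th factor is at most $C\bar f_{g_j}(y_jv_j,y_j'v_j')$, where
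$$\bar f_g:=\mathbf 1\{d_0\ge3a/4\}\,\mathbf 1\{d_i\le2\varepsilon\text{ for }0\le i<g\}\,e^{-D_g/2}.$$
This bound does not involve $v_l,v_l'$ for $l>j$. Integrating in the order $j=J,\dots,1$, we bound the integral in (3.1) by
$$\prod_{j=1}^JC\sup_{y,y'}\mathbb E\,\bar f_{g_j}(yv,y'v'),\tag{3.2}$$
where $v,v'$ are independent and uniform on $\mathcal B$.

*Step 3: a single run.* We claim that
$$\sup_{y,y'}\mathbb E\,\bar f_g(yv,y'v')\le Ce^{-hg}g^{-3/2},\tag{3.3}$$
and that the bound $Ce^{-hg}$ holds without the lower bound on $d_0$.

The expectation vanishes unless $y'=yw$ with $|w|\le3\varepsilon$. Then $y'v'=(yv)(v^{-1}wv')$, and $|v^{-1}wv'|\le4\varepsilon$. Factorise $v^{-1}w=szu$. As $\varepsilon$ is small, the factors of $v^{-1}wv'$ are $s$, $z$ and $uv'$. When $\bar f_g\ne0$, Lemma 2.1(b) gives
$$\|\alpha^{g-1}(uv')\|\le2C_0\varepsilon,\qquad D_g\ge g\|z\|^2/C_0^2.$$
For fixed $v$, the first condition has probability at most $Ce^{-hg}$ in $v'$. This proves the weaker bound, and hence (3.3) for bounded $g$.

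For large $g$, the same condition gives $\|uv'\|\le a/4$. So $d_0\ge3a/4$ forces $\|s\|+\|z\|\ge a/2$. Since $s$ and $z$ do not depend on $v'$, it suffices to prove that, uniformly in $w$,
$$\mathbb P\big(\|s\|+\|z\|\ge a/2,\ \|z\|\le\delta\big)\le C\delta^3\qquad(\delta>0).\tag{3.4}$$
Indeed, (3.4) bounds the expectation of $e^{-cg\|z\|^2}\mathbf 1\{\|s\|+\|z\|\ge a/2\}$ by $Cg^{-3/2}$.

Consider the compact set of pairs $(w,v)$ with $|w|\le3\varepsilon$, $v\in\mathcal B$ and $\|s\|+\|z\|\ge a/2$. A point with $z\ne1$ has a neighbourhood that contributes nothing to (3.4) for small $\delta$. At a point with $z=1$, we have $s\ne1$. By (2.1) and Assumption 3.1, the derivative of $z$ in $v$ then has rank at least three. So $w$, three coordinates of $z$, and $\dim G^u-3$ coordinates of $v$ form a chart near that point. A smaller neighbourhood thus contributes $O(\delta^3)$, uniformly in $w$. A finite cover proves (3.4), and with it (3.3).

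*Step 4: summation.* A set of $b$ far times in $[0,n)$ is determined by the lengths, possibly zero, of the runs immediately following them. Also $\sum_jg_j=n-b$. By (3.1)–(3.3),
$$e^{hn}\iint e^{-\beta D_n}\,d\mu\,d\mu\le C\sum_{b\ge0}\Big[e^{h-\beta\varepsilon^2}\Big(1+C\sum_{g\ge1}g^{-3/2}\Big)\Big]^b.$$
The right hand side is finite for large $\beta$. $\square$

*Proof of Theorem 3.1.* The sets $B_n(x',\sigma^2/4)$, $x'\in\mathcal N$, are disjoint. On each of them, $D_n(X,\cdot)\le2D_n(X,x')+\sigma^2/2$. Lemma 2.1(c) and Proposition 3.1 give
$$\mathbb E\sum_{x'\in\mathcal N}e^{-2\beta D_n(X,x')}\le C\sigma^{-\dim M}n^{k/2}.\tag{3.5}$$
Put $Z=(Z_i)_{0\le i<n}$, $\Delta(x')=(H(F^ix')-H(F^iX))_{0\le i<n}$, and
$$W(x'):=\frac{\langle Z,\Delta(x')\rangle}{2\sigma}-\frac{|\Delta(x')|^2}{8\sigma^2}-2\beta D_n(X,x').$$
The assumption on the noise gives $\mathbb E[e^{W(x')}\mid X]\le e^{-2\beta D_n(X,x')}$. By Jensen's inequality and (3.5),
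$$\mathbb EW(\hat X)\le\log\mathbb E\sum_{x'\in\mathcal N}e^{W(x')}\le C\log(n/\sigma).\tag{3.6}$$

Choose $X_*\in\mathcal N$, depending only on $X$, with $D_n(X,X_*)\le\sigma^2$. By the definition of $\hat X$, we have $|\sigma Z-\Delta(\hat X)|^2\le|\sigma Z-\Delta(X_*)|^2$. Taking expectations,
$$2\sigma\,\mathbb E\langle Z,\Delta(\hat X)\rangle\ge\mathbb E|\Delta(\hat X)|^2-C\sigma^2.$$
For $n>j_0$, we have $|\Delta(x')|^2\ge c_HD_n(X,x')$ with a constant $c_H>0$. To see this, apply Assumption 1.1 at the first $n-j_0$ times, and use the Lipschitz continuity of $F$ for the remaining ones. Therefore
$$\mathbb EW(\hat X)\ge\Big(\frac{c_H}{8\sigma^2}-2\beta\Big)\mathbb ED_n(X,\hat X)-C.$$
Together with (3.6), this proves the result when $\sigma^2\le\min(1/4,\,c_H/32\beta)$. $\square$

## 4 Lower bounds for at most two neutral directions

**Assumption 4.1.** The algebra $\mathfrak g^0$ is abelian, $k\in\{1,2\}$, and $L_s$ is onto for some $s$. There are $r,\kappa_0,C>0$ such that for smooth $f,f'$ and $n\ge0$,
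$$|\mu(f\cdot f'\circ F^n)-\mu(f)\mu(f')|\le Ce^{-\kappa_0n}\|f\|_{C^r}\|f'\|_{C^r}.\tag{4.1}$$

**Theorem 4.1 (Lower bound at every noise level).** Under Assumptions 2.1 and 4.1, we have $\inf_nR_n(\sigma)>0$ for every Lipschitz $H$ and every $\sigma>0$.

We will construct many competitors to the true trajectory, all at low cost. Identify a neighbourhood of $1$ in $G^0$ isometrically with a ball in $(\mathbb R^k,+)$. The first lemma describes a move along an anti-leaf after which the competitor approaches the true trajectory again, with a new neutral offset.

**Lemma 4.1 (Jumps).** There are an open set $O\subset M$, a smooth map $\chi:O\to\mathbb R^k$, and constants $a_0,r_1,C_1>0$ with the following properties.

(a) The map $\chi$ vanishes at some $x_0\in O$, and its derivative along $G^u$-orbits is onto everywhere in $O$.

(b) If $y\in O$ and $y'=ysz$ with $\|s\|,|z|\le r_1$, then there is $v\in G^u$ such that $y'v=ys'z'$, where
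$$\|v\|,\|s'\|\le C_1,\qquad|z'-z-\chi(y)|\le C_1\|s\|,\qquad d(y,ys')\ge3a_0.$$

Jumps will be used in pairs whose offsets nearly cancel. For a large integer $N$, put
$$\delta:=N^{-1/k},\qquad Q:=\{q\in\delta\mathbb Z^k:|q|\le3\delta\}.$$
A *$q$-detour* for $x$ is a pair of integers $(t,g)$ with $N\le t<2N$ and $N^{1/4}\le g\le N^{1/2}$, such that $F^tx,F^{t+g}x\in O$ and
$$|\chi(F^tx)|\le2g^{-1/k},\qquad|\chi(F^tx)+\chi(F^{t+g}x)-q|\le\delta.$$

**Lemma 4.2 (Abundance of detours).** Fix $L$. With $\mu$-probability tending to one as $N\to\infty$, the point $x$ has, for every $q\in Q$, $q$-detours with at least $L$ distinct values of $t$.

Both lemmas are proved in the Appendix.

*Proof of Theorem 4.1.* Fix an integer $T_0\ge1$ with $2C_1\theta^{T_0}/(1-\theta)\le a_0/2$. We will choose $L$ large, and then $N$ large. Split $[0,n)$, where $n=3Nl$, into $l$ blocks of length $3N$. Call the block starting at $3Nj$ *good* for $x$ if, for each $q\in Q$, the point $F^{3Nj}x$ has $L$ $q$-detours whose first times are at least $T_0$ apart. Fix such a list for each $q$. Let $J(x)$ be the number of good blocks. Lemma 4.2, applied with $LT_0$, gives $\mathbb EJ(X)\ge l/2$ for large $N$.

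*Construction of the competitors.* Start with $x'=x$, and treat the blocks in order. We maintain the property that at the start $i$ of each block, $F^ix'=F^i(x)sz$ with $\|s\|\le C_1$ and $|z|\le2\delta$. In a block that is not good, we do nothing.

In a good block, choose $q\in Q$ with $|q+z|\le\delta/\sqrt2$, and select one of the $L$ $q$-detours. At each of its two times $t$, now measured from time $0$, apply Lemma 4.1(b) to $F^tx$ and $F^tx'$, and replace $x'$ by $x'\alpha^{-t}(v)$.

Before each jump, the stable factor has contracted for at least $N^{1/4}$ steps. So for large $N$ the lemma applies, and its error $C_1\|s\|$ is $o(\delta)$. Between the two jumps the offset has norm at most $3g^{-1/k}$. After the second, its norm is at most $\delta/\sqrt2+\delta+o(\delta)\le2\delta$, as required. We obtain $L^{J(x)}$ final points $x'$.

*Their cost.* Let $\mathcal T$ be the set of jump times of a final point, and $z_i$ its offset after the jumps up to time $i$. The effect of earlier jumps decays along the leaf, and that of later jumps decays along the anti-leaf. Hence
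$$d(F^ix,F^ix')\le|z_i|+C_1\sum_{t\in\mathcal T}\theta^{|i-t|}.\tag{4.2}$$
Since $k\le2$, each block contributes at most $12N\delta^2+9g^{1-2/k}\le21$ to $\sum_i|z_i|^2$. Also $|\mathcal T|\le2l$. Young's convolution inequality now gives $D_n(x,x')\le C_2l$, where $C_2$ does not depend on $L$ or $N$.

*Their separation.* Take two different sequences of choices, and consider the first block in which they differ. Let $t$ be the earlier of their first jump times in that block. By Lemma 4.1(b), the competitor which jumps at $t$ is then at distance at least $3a_0-o(1)\ge2a_0$ from $F^tx$. The other has no jump less than $T_0$ steps from $t$, so by (4.2) its distance is at most $2\delta+a_0/2\le a_0$. The competitors are thus $a_0$-separated in $D_n^{1/2}$.

*Conclusion.* Put $\rho=\min(1,a_0/3)$ and $C_3=2C_2+2$. The sets $B_n(x',\rho^2)$ are disjoint and contained in $B_n(x,C_3l)$. By Lemma 2.1(c),
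$$\mu(B_n(x,C_3l))\ge cL^{J(x)}n^{-k/2}e^{-hn}.$$
Lemma 1.1(a) then yields
$$I(X;Y^{(n)})\le hn-l\Big(\frac{\log L}2-\frac{\operatorname{Lip}(H)^2C_3}{2\sigma^2}\Big)+C\log n.$$
Choose $L$ so that the bracket is at least $1$, fix $N$ accordingly, and let $l\to\infty$. We get
$$\liminf_n n^{-1}I(X;Y^{(n)})\le h-\frac1{3N}.$$
By Lemma 1.1(b), the system is not recoverable at level $\sigma$. $\square$

## 5 Characterisation of the systems that can be denoised

In this section we return to the general model (1.1), with no smoothness or homogeneity. A *self-joining* is an $F\times F$-invariant law $\nu$ of a pair $(X,X')$ with both marginals equal to $\mu$. Its relative entropy and its distortion are
$$h(\nu):=\sup_P\lim_{n\to\infty}\frac1n\operatorname{Ent}(P_n(X')\mid X),\qquad\mathcal D(\nu):=\mathbb E|H(X')-H(X)|^2.$$
Let $K\in[0,\infty]$ be the supremum of $h(\nu)/\mathcal D(\nu)$ over the self-joinings with $\mathcal D(\nu)>0$, and put $K=0$ if there are none. This constant does not involve the noise.

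**Theorem 5.1 (Characterisation of recoverability).** Under Assumption 1.1,
$$\frac1{8K}\le\sigma_c^2\le\frac1{2K}.$$
In particular, Gaussian noise of some positive variance can be removed if and only if $K<\infty$.

*Proof.* Suppose first that the system is recoverable at level $\sigma$, and let $(X,X')$ have law $\nu$. Generate observations $Y'$ from $X'$ with independent noise. Comparing their conditional law with the Gaussian law centred at $(H(F^iX))_{0\le i<n}$ gives $I(X';Y'^{(n)}\mid X)\le n\mathcal D(\nu)/2\sigma^2$. By Lemma 1.1(b),
$$\operatorname{Ent}(P_n(X')\mid X)\le I(X';Y'^{(n)}\mid X)+\operatorname{Ent}(P_n(X')\mid Y'^{(n)})\le\frac{n\mathcal D(\nu)}{2\sigma^2}+o(n).$$
Hence $K\le1/2\sigma^2$.

Conversely, suppose that $8K\sigma^2<1$. Draw $X'$ from the conditional law of $X$ given $(Y_i)_{i\in\mathbb Z}$, conditionally independently of $X$. The process $(F^iX,F^iX',Z_i)$ is stationary, so the law $\nu$ of $(X,X')$ is a self-joining. By symmetry, $\mathbb E|Y_0-H(X')|^2=\mathbb E|Y_0-H(X)|^2$, that is,
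$$2\sigma\,\mathbb E\langle Z_0,H(X')-H(X)\rangle=\mathcal D(\nu).\tag{5.1}$$
Let $\tilde H$ be constant on the cells of a finite partition $P$. Put $\tilde\Delta=(\tilde H(F^iX')-H(F^iX))_{0\le i<n}$ and $Z=(Z_i)_{0\le i<n}$, and set
$$W:=\frac{\langle Z,\tilde\Delta\rangle}{2\sigma}-\frac{|\tilde\Delta|^2}{8\sigma^2}.$$
Given $X$, the integral of $e^W$ under the product of the conditional laws of $Z$ and $P_n(X')$ is one. The Donsker–Varadhan inequality therefore gives
$$\mathbb EW\le I(Z;P_n(X')\mid X)\le\operatorname{Ent}(P_n(X')\mid X).$$
Divide by $n$, let $n\to\infty$, and then let $\tilde H\to H$ uniformly. By (5.1),
$$\frac{\mathcal D(\nu)}{8\sigma^2}\le h(\nu).$$
As $8K\sigma^2<1$, this forces $\mathcal D(\nu)=0$. Stationarity and Assumption 1.1 give $X'=X$ almost surely. So the conditional law of $X$ is a point mass. $\square$

**Remark 5.1.** The product joining has $h(\nu)=h_\mu(F)$. Thus positive entropy implies $K>0$, and so $\sigma_c<\infty$.

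## 6 Applications

### 6.1 Application to the frame flow

*Proof of Theorem 2.1.* We have $M=\Gamma\backslash G$, where $G\cong SO(m,1)^\circ$ is the identity component of the group preserving $2x_0x_m+x_1^2+\dots+x_{m-1}^2$. The map is $F(x)=xa_\tau$, with $a_\tau=\operatorname{diag}(e^\tau,I_{m-1},e^{-\tau})$, so $\alpha(w)=a_\tau^{-1}wa_\tau$. The Lie algebra consists of the matrices
$$\begin{pmatrix}t&\xi^{\mathsf T}&0\\ \zeta&A&-\xi\\0&-\zeta^{\mathsf T}&-t\end{pmatrix},\qquad t\in\mathbb R,\quad \xi,\zeta\in\mathbb R^{m-1},\quad A^{\mathsf T}=-A.$$
The coordinates $\xi$, $(t,A)$ and $\zeta$ describe $\mathfrak g^s$, $\mathfrak g^0$ and $\mathfrak g^u$. Assumption 2.1 holds with $\theta=e^{-\tau}$.

For $s=\exp(\xi)$, we have $\operatorname{Ad}(s^{-1})\zeta=\zeta-[\xi,\zeta]+\frac12[\xi,[\xi,\zeta]]$, and the last term lies in $\mathfrak g^s$. In the coordinates $(t,A)$, this gives
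$$L_s\zeta=-[\xi,\zeta]=-\big(\langle\xi,\zeta\rangle,\ \xi\zeta^{\mathsf T}-\zeta\xi^{\mathsf T}\big).$$
For $\xi\ne0$, this vanishes only if $\zeta$ is both orthogonal and parallel to $\xi$. So $L_s$ has rank $m-1$.

If $m\ge4$, then Assumption 3.1 holds, and (a) follows from Theorem 3.1 and Remark 5.1. If $m\in\{2,3\}$, then $\mathfrak g^0$ is abelian of dimension $m-1$, and $L_s$ is onto for $s\ne1$. The mixing estimate (4.1) is the cocompact case of [16, Theorem 1.1]. Theorem 4.1 gives (b). $\square$

**Remark 6.1.** These systems have no homoclinic coupling. If the trajectories of $x\ne x'$ are asymptotic in both time directions, then Lemma 2.1(b) and its time reversal give $x'=xs=xu$ with $s\ne1$. Writing $x=\Gamma w$, we get $w^{-1}\gamma w=su^{-1}$ for some $\gamma\in\Gamma$. Since $L_s\ne0$, (2.1) shows that such points $w$ lie in countably many hypersurfaces. So (b) does not follow from [10, Theorem 4].

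### 6.2 Application to nilmanifold automorphisms

The next family shows that the number three in Assumption 3.1 is sharp even among isomorphic systems. Consider the $4\times4$ integer matrices
$$A_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes I_2,\qquad A_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2,\qquad A_3=\begin{pmatrix}0&1\\-1&0\end{pmatrix}^{\otimes2}.$$
They are symmetric, square to the identity, and anticommute. For $k\in\{1,2,3\}$, give $G_k=\mathbb R^4\times\mathbb R^4\times\mathbb R^k$ the product
$$(x,y,z)(x',y',z')=\Big(x+x',\ y+y',\ z+z'+\big(\langle A_jx,y'\rangle-\langle A_jx',y\rangle\big)_{j\le k}\Big).$$
The automorphism $(x,y,z)\mapsto(2x+y,x+y,z)$ preserves the lattice $\mathbb Z^{8+k}$. It induces a diffeomorphism $F_k$ of the quotient.

**Proposition 6.1.** With respect to volume, the maps $F_1,F_2,F_3$ are exponentially mixing, Bernoulli, and measurably isomorphic. Under Assumption 1.1, we have $0<\sigma_c<\infty$ for $F_3$, and $\sigma_c=0$ for $F_1$ and $F_2$.

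*Proof.* A nilmanifold automorphism whose maximal toral quotient is ergodic is exponentially mixing and Bernoulli; see [5]. Here that quotient is a hyperbolic automorphism of $\mathbb T^8$. All three maps have entropy $8\log\phi$, where $\phi$ is the golden ratio, so they are isomorphic by Ornstein's theorem.

The stable and unstable vectors are $(-\xi,\phi\xi,0)$ and $(\phi\zeta,\zeta,0)$. Their bracket is $-2(1+\phi^2)(\langle A_j\xi,\zeta\rangle)_{j\le k}$. The vectors $A_j\xi$ are orthogonal and have length $|\xi|$, so $L_s$ has rank $k$ for every $s\ne1$. Theorems 3.1 and 4.1 and Remark 5.1 now apply. $\square$

## A Appendix

Assumptions 2.1 and 4.1 are in force throughout.

### A.1 Proof of the existence of jumps

*Proof of Lemma 4.1.* Since $L_{\alpha(s)}=L_s\circ D\alpha^{-1}$, there is an arbitrarily small $s_1\ne1$ with $L_{s_1}$ onto. Fix one.

We first find $y_1\in M$ and $u_1\in G^u$ such that $y_1u_1=y_1w$, with $w$ arbitrarily close to $s_1$. Fix $o\in M$ and a small ball in $M$. By mixing, for large $n$ the ball contains points $p,p'$ with $F^np$ close to $o$ and $F^np'$ close to $os_1$. Write $p=p'szu$ with small factors. Then
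$$F^n(p)\,\alpha^n(u^{-1})=F^n(p')\,\alpha^n(s)\,z$$
is close to $os_1$. So we may take $y_1=F^np$ and $u_1=\alpha^n(u^{-1})$.

By (2.1) and the implicit function theorem, there is a small $v_1\in G^u$ with $z(v_1^{-1}w)=1$. Put $x_0=y_1v_1$ and $\gamma=v_1^{-1}wu_1^{-1}v_1$. Then $x_0\gamma=x_0$, and $\gamma=s_0u_0$ with $u_0\in G^u$ and $s_0$ close to $s_1$. In particular, $L_{s_0}$ is onto and $0<|s_0|<r_0$.

For $y=x_0w'$ with $w'$ small, the element $\gamma_y=w'^{-1}\gamma w'$ fixes $y$. Define $\chi$ by the local factorisation $\gamma_y=s_y\chi(y)u_y$ near $s_0u_0$. By (2.1), its derivative along $x_0G^u$ at $x_0$ is $-L_{s_0}$. This gives (a) on a small neighbourhood $O$.

For (b), factorise $\gamma_ysz=s'z'u'$, and take $v=u'^{-1}$. Then $y'v=y\gamma_yszv=ys'z'$. The factors are smooth in $(y,s,z)$. When $s=1$, they are $s_y$, $\chi(y)z$ and $z^{-1}u_yz$. After shrinking $O$ and $r_1$, the stated bounds follow with $a_0=|s_0|/4$. $\square$

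### A.2 A decorrelation estimate

**Lemma A.1.** There are $C,\kappa>0$ with the following property. Take at most four functions $f_j$, bounded by $1$ and with Lipschitz constants at most $\Lambda$, where $\Lambda\ge1$. Take times $t_1\le t_2\le\cdots$ with $t_{i+1}-t_i\ge\ell$ for some $i$. Then
$$\Big|\operatorname{Cov}_\mu\Big(\prod_{j\le i}f_j\circ F^{t_j},\ \prod_{j>i}f_j\circ F^{t_j}\Big)\Big|\le C\Lambda e^{-\kappa\ell}.$$

*Proof.* Put $T=t_{i+1}-t_i$, and
$$f=\prod_{j\le i}f_j\circ F^{t_j-t_i},\qquad f'=\prod_{j>i}f_j\circ F^{t_j-t_{i+1}}.$$
The function $f$ is $4\Lambda$-Lipschitz along $G^0$ and $G^u$. The functions $f'$ and $f'\circ F^T$ are $4\Lambda$-Lipschitz along $G^0$ and $G^s$.

Let $|w|\le\eta$, and write $w=szu$. Then $f(xw)=f(xs)+O(\Lambda\eta)$. Substituting $xs^{-1}$ for $x$ shows that replacing $f$ by $f(\cdot\,w)$ changes $\mu(f\cdot f'\circ F^T)$ by $O(\Lambda\eta)$. Averaging over $w$ with a smooth kernel, we may replace $f$ by a function $f_\eta$ with the same mean, $\|f_\eta\|_{C^1}\le C/\eta$, and $\|f_\eta\|_{C^r}\le C\eta^{-r}$.

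Next let $|w|\le\eta^2$, and write $w=uzs$. Then $f'(yw)=f'(yu)+O(\Lambda\eta^2)$. Substituting $x\alpha^{-T}(u^{-1})$ for $x$ changes $f_\eta$ by $O(\eta)$. So we may also smooth $f'$ at scale $\eta^2$, at a further cost $O(\Lambda\eta)$.

By (4.1), the covariance is $O(\Lambda\eta+e^{-\kappa_0\ell}\eta^{-3r})$. Take $\eta=ce^{-\kappa_0\ell/(3r+1)}$. $\square$

### A.3 Proof of the abundance of detours

*Proof of Lemma 4.2.* Choose a unit vector $V\in\mathfrak g^u$ and a small closed ball $O''\subset O$ around $x_0$ on which the first coordinate of $\chi$ has derivative at least $c$ along $V$. Let $O'$ be the concentric closed ball of half the radius, and let $\lambda_*$ be the radius of $O'$. Put $E(\rho)=\{x\in O':|\chi(x)|\le\rho\}$. Since $\chi$ is a submersion,
$$\mu\{x\in O'':|\chi(x)-p|\le\rho\}\le C\rho^k\qquad\text{for all }p\text{ and }\rho.\tag{A.1}$$

*Short returns.* We first show that
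$$\mu\big(E(\rho)\cap F^{-j}E(\rho)\big)\le C\rho^k(\theta^{|j|}+\rho)\qquad(j\in\mathbb Z).\tag{A.2}$$
By invariance we may assume $j\ge0$. Put $\lambda_0=\min(\lambda_*,\rho\theta^{-j})$. In the integral of the indicator, replace $x$ by $x\alpha^{-j}(\exp\lambda V)$, and average over $\lambda\in[0,\lambda_0]$.

This moves $x$ by at most $\min(\lambda_*,\rho)$. So only points $x\in O''$ with $|\chi(x)|\le C\rho$ contribute, and these have measure $O(\rho^k)$. If the curve $F^j(x)\exp(\lambda V)$, $\lambda\in[0,\lambda_0]$, meets $O'$, then it lies in $O''$. It therefore spends a parameter length at most $C\rho$ in $E(\rho)$. The resulting bound $C\rho^k\rho/\lambda_0$ proves (A.2).

*First moment.* Since $|Q|$ is bounded, it suffices to treat one $q\in Q$. Take smooth functions $\psi$ on $M$ and $\omega$ on $\mathbb R^k$ with values in $[0,1]$. Let $\psi$ be supported in $O'$ and equal to $1$ near $x_0$. Let $\omega$ be supported in the open ball of radius $1/2$, with $\omega(0)=1$. For $p\in\delta\mathbb Z^k$, put
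$$\varphi_p=\psi\cdot\omega\big((\chi-p)/\delta\big).$$
These functions have disjoint supports and Lipschitz constants $O(N)$. Uniformly for $p$ near $0$, we have $\mu(\varphi_p)\asymp\delta^k=1/N$.

For $(t,g)$ in the range defining detours, set
$$A_{t,g}=\sum_{|p|\le g^{-1/k}}(\varphi_p\circ F^t)(\varphi_{q-p}\circ F^{t+g}),\qquad S_t=\sum_gA_{t,g},\qquad S=\sum_tS_t.$$
If $A_{t,g}(x)>0$, then $(t,g)$ is a $q$-detour for $x$. For large $N$, the sums $\sum_p\varphi_p$ and $\sum_p\varphi_{q-p}$, over the same range of $p$, are at most the indicator of $E(2g^{-1/k})$.

Put $\ell=(\log N)^2$. By Lemma A.1, expectations factorise across time gaps longer than $\ell$, with errors smaller than every power of $N$. All our sums have polynomially many terms, so the total error is $o(1)$. We omit these errors below.

The sum defining $A_{t,g}$ has $\asymp N/g$ terms. Hence $\mu(A_{t,g})\asymp1/(Ng)$, and
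$$\mu(S)\asymp\log N.\tag{A.3}$$

*Second moment.* Call two times *near* if they differ by at most $\ell$. Given $(t,g)$ and $(\bar t,\bar g)$, consider the four times $t,\ t+g,\ \bar t,\ \bar t+\bar g$. As $g,\bar g>2\ell$ for large $N$, each is near at most one of the others. There are three cases.

1. *No two times are near.* Then the covariance of $A_{t,g}$ and $A_{\bar t,\bar g}$ is negligible.

2. *Exactly one pair is near.* Each of the two isolated times contributes a factor $O(1/N)$. The factor from the near pair, summed over $p$ and $\bar p$, is at most $\mu(E(2g^{-1/k}))\le C/g$. For each $(t,g)$ there are $O(\ell N^{1/2})$ such $(\bar t,\bar g)$. The total contribution is $O(\ell N^{-1/2}\log N)=o(1)$.

3. *Two pairs are near.* Then $j=\bar t-t$ and $j'=\bar t+\bar g-t-g$ both lie in $[-\ell,\ell]$, and $\mu(A_{t,g}A_{\bar t,\bar g})$ equals
$$\sum_{p,\bar p}\mu(\varphi_p\cdot\varphi_{\bar p}\circ F^j)\,\mu(\varphi_{q-p}\cdot\varphi_{q-\bar p}\circ F^{j'}).$$
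Bound either factor by $C/N$, and sum the other using (A.2) with $\rho=4g^{-1/k}$. This is allowed because $\bar g\ge g/2$. We obtain the bound
$$\frac C{Ng}\Big(\theta^{\max(|j|,|j'|)}+N^{-1/8}\Big).$$
Its sum over $j,j'$ is $O(1/(Ng))$, so the total contribution is $O(\log N)$.

It follows that $\operatorname{Var}S=O(\log N)$. Pairs with $t=\bar t$ belong to the last two cases, so also $\mu(\sum_tS_t^2)=O(\log N)$. By (A.3) and the inequalities of Chebyshev and Markov, with probability tending to one,
$$S\ge c\log N\qquad\text{and}\qquad\sum_tS_t^2\le(\log N)^{3/2}.$$
On this event, the Cauchy–Schwarz inequality shows that $S_t>0$ for at least $c^2(\log N)^{1/2}$ values of $t$. This exceeds $L$ for large $N$. $\square$
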